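# The Kazhdan–Lusztig order on standard tableaux is NP-hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that it is NP-hard to decide whether two permutations are related in the Kazhdan–Lusztig left preorder, or equivalently whether one primitive ideal of $U(\mathfrak{sl}_N)$ contains another. The same construction gives two counterexamples in rank 16. The left order differs from the inclusion order on orbital variety closures, and the indecomposability conjecture of Kildetoft and Mazorchuk is false.

## Introduction

Green [6] described the canonical bases of the Temperley–Lieb quotients of types $B$ and $H$ by decorated tangles. One of his motives was to obtain a combinatorial description of the Kazhdan–Lusztig cells that contain fully commutative elements; see also [7]. In type $A$ the diagrams give both the cells and the order between them: two fully commutative left cells are comparable when the cups of one diagram all occur in the other [17].

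For the whole symmetric group, the left cells are indexed by standard tableaux [12]. The order between them is the inclusion order on primitive ideals of $U(\mathfrak{sl}_N)$ with trivial central character [21], and its combinatorial description has been sought since about 1980. Several combinatorial orders are known to approximate it, and they determine it for special shapes [18, 20].

We show that no efficient description exists unless $\mathrm P=\mathrm{NP}$: comparing two left cells is NP-hard (Theorem 2.1.1). We also show that every arrow of the Kazhdan–Lusztig graph of $S_n$ can be recovered from the order on the cells of a larger symmetric group (Theorem 2.1.3).

The smallest interesting case of the construction settles two further questions. First, the left order has been conjectured to agree with the inclusion order on closures of orbital varieties; see [18, 20]. Williamson's reducible associated variety [22] removed the expected reason for this agreement, and we show that the agreement itself fails (Theorem 2.2.1). Second, Kildetoft and Mazorchuk [13] conjectured that an indecomposable projective functor sends a simple highest weight $\mathfrak{sl}_N$-module to zero or to an indecomposable module. This holds for fully commutative parameters [17], and it has been studied in connection with Kostant's problem [14, 15]. We show that it is false in general (Theorem 2.3.1).

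The proofs have two parts. In §3 we reduce comparisons in the left order to the action of raising operators on a canonical basis. In §4 we construct Schubert varieties for which this action is computed by products of linear forms attached to a graph. The counterexamples are treated in §5.

The padding of words in §3 is close in spirit to the embedding of singularities into a cell by Lanini and McNamara [16]. The Euler class calculations in §4, and the device of bringing blocks to a boundary one at a time, owe much to Williamson [23]. The example in §5 contains the singularity of Kashiwara and Saito [11]. Complexity theory has been used to exclude other combinatorial descriptions, for example in [8]. We know of no earlier hardness theorem for the left order, and of no earlier counterexample to either conjecture.

## 1. Preliminaries

### 1.1 Cells in the symmetric group

Let $\mathcal H$ be the Hecke algebra of $S_N$ over $\mathcal A=\mathbb Z[v,v^{-1}]$, with Kazhdan–Lusztig basis $\{C'_x\}$. Permutations are written in one-line notation, so left multiplication acts on values.

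The structure constants of this basis lie in $\mathbb N[v,v^{-1}]$. Hence the left preorder of [12] can be defined as follows: $y\le_Lx$ if $C'_y$ occurs in $hC'_x$ for some product $h$ of elements $C'_s$, with $s$ a simple reflection. The right preorder $\le_R$ is defined in the same way, and $\sim_L$ and $\sim_R$ are the associated equivalence relations.

Let $\lambda(x)$ be the partition formed by the *column* lengths of the Robinson–Schensted shape of $x$. We write $\trianglerighteq$ for the dominance order, which compares partial sums.

**Theorem 1.1.1** ([12, 5]).

(i) We have $x\sim_Ly$ if and only if $x$ and $y$ have the same recording tableau.

(ii) If $y\le_Lx$ or $y\le_Rx$, then $\lambda(y)\trianglerighteq\lambda(x)$.

(iii) If $x\sim_Ry$, then $x$ and $y$ have the same left descent set.

By (i), the preorder $\le_L$ induces a partial order on the standard tableaux with $N$ boxes.

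### 1.2 Words and partial flags

Fix an alphabet $1,\dots,k$. The *content* of a word is the sequence $c=(c_1,\dots,c_k)$ of multiplicities of its letters. A word is a *lattice word* if, for each $a$, every initial segment contains at least as many letters $a$ as letters $a+1$.

**Definition 1.2.1.** Let $u$ be a word of length $N$. The permutation $u^+$ is obtained by numbering the letters of $u$ with $1,\dots,N$. Smaller letters receive smaller numbers, and equal letters are numbered from right to left.

Let $W_c$ be the Young subgroup of type $c$, with longest element $w_c$. As $u$ runs over the words of content $c$, the permutation $u^+$ runs over the longest elements of the cosets $W_cx$.

**Lemma 1.2.2.** If $u$ has content $c$, then $\lambda(u^+)\trianglerighteq c$. If $u$ is a lattice word, then $\lambda(u^+)=c$.

*Proof.* The occurrences of each letter give a decreasing subsequence of $u^+$, so the first claim follows from Greene's theorem. The reverse of a lattice word of content $c$ has insertion shape $c$, and reversing a permutation transposes its shape. $\square$

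Let $V=\mathbb C^N$, with a fixed complete flag $G_\bullet$ whose stabilizer is the Borel subgroup $\mathcal B$. Let $\mathrm{Fl}_c$ be the variety of flags $0=F_0\subset\dots\subset F_k=V$ with $\dim F_a/F_{a-1}=c_a$. Its $\mathcal B$-orbits are the sets
$$X_u=\bigl\{F:\dim(F_a\cap G_j)=\#\{i\le j:u_i\le a\}\text{ for all }a,j\bigr\},$$
where $u$ has content $c$.

Let $I_u$ be the rational intersection cohomology complex of $\overline{X_u}$, and let $K_c$ be the free $\mathcal A$-module on these complexes. The assignment $I_u\mapsto C'_{u^+}$ identifies $K_c$ with the right ideal $C'_{w_c}\mathcal H$. For a semisimple complex $J$, we write $[J:I_t]$ for the total number of shifts of $I_t$ among its summands.

**Definition 1.2.3.** Consider the variety of pairs $(F,F')$ of flags in which $F_a$ has codimension $m$ in $F'_a$, and $F_b=F'_b$ for $b\ne a$. The *raising operator* $E_a^{(m)}$ is given by pulling back from $F$ and pushing forward to $F'$, with the shift that makes it commute with duality. We write $E_a=E_a^{(1)}$. A *raising monomial* is a product of raising operators. *Lowering* operators and monomials are defined by the opposite correspondences.

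The operator $E_a^{(m)}$ adds $m\alpha_a$ to the content, where $\alpha_a$ has entry $1$ in position $a$ and $-1$ in position $a+1$.

**Theorem 1.2.4** ([1, 9]). Over $\mathbb Q(v)$, the raising and lowering operators define an action of the quantized enveloping algebra of $\mathfrak{gl}_k$ on $\bigoplus_cK_c$. Its image is $\operatorname{End}_{\mathcal H}(\bigoplus_cK_c)$.

If $z$ is longest in $W_dzW_c$, then the map
$$\varphi_z:K_c\to K_d,\qquad C'_{w_c}h\mapsto C'_zh,$$
is convolution with the intersection cohomology complex of the corresponding $GL_N$-orbit closure in $\mathrm{Fl}_d\times\mathrm{Fl}_c$.

Since $C'_{w_c}$ is a nonzero multiple of an idempotent, every homomorphism $K_c\to K_d$ is left multiplication by an element of $\mathbb Q(v)\otimes\mathcal H$. Every basis element occurring in the image of $C'_x$ is therefore indexed by some $y\le_Lx$.

### 1.3 A multiplicity formula

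The following is a special case of the description of multiplicities by intersection forms [3, 10].

**Lemma 1.3.1.** Let $\Omega$ be an open subset of $\mathrm{Fl}_c$ containing $X_t$. Let $f:M\to\Omega$ be a proper map from a smooth connected variety, such that $f_*\mathbb Q$ is, up to shift, the restriction of a sum $J$ of shifts of complexes $I_u$. Suppose that $f^{-1}(X_t)$ is a fibre bundle over $X_t$ with smooth connected fibre $Y$.

Then $[J:I_t]$ is the rank of the endomorphism of $H^*(Y)$ given by multiplication by the Euler class of the normal bundle of $f^{-1}(X_t)$ in $M$.

*Proof.* Let $i$ be the inclusion of $X_t$, and consider the natural map $i^!\to i^*$ on stalk cohomology. It is an isomorphism on $I_t$. It vanishes on every other $I_u$, by the support conditions. Its rank on $J$ is thus $[J:I_t]$. By base change and the Thom isomorphism, the map for $f_*\mathbb Q$ is multiplication by the Euler class. $\square$

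## 2. Main results

### 2.1 The left order

**Theorem 2.1.1.** It is NP-hard, under polynomial time many-one reductions, to decide whether $y\le_Lx$ for given $x,y\in S_N$.

The Robinson–Schensted correspondence is computable in polynomial time, so the theorem applies equally to the order on standard tableaux.

Let $L_x$ be the simple $\mathfrak{sl}_N$-module with highest weight $x\cdot0$. By work of Joseph and Vogan [21], together with the Kazhdan–Lusztig conjecture, we have $\operatorname{Ann}L_y\subset\operatorname{Ann}L_x$ if and only if $y\le_Lx$.

**Corollary 2.1.2.** It is NP-hard to decide whether $\operatorname{Ann}L_y\subset\operatorname{Ann}L_x$. Unless $\mathrm{NP}=\mathrm{coNP}$, failures of this inclusion cannot always be certified by data that can be checked in polynomial time.

The second statement excludes, for example, any complete criterion that asks for a dominance inequality after every polynomially long sequence of polynomial time tableau operations.

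**Theorem 2.1.3.** Let $x,y\in S_n$, and let $s$ be a simple reflection with $sx>x$ and $sy<y$. One can compute in polynomial time permutations $\hat x,\hat y$ of degree $n+n^2(n-1)/2$ such that $\hat y\le_L\hat x$ if and only if $C'_y$ occurs in $C'_sC'_x$.

### 2.2 Orbital varieties

Let $\mathfrak n$ be the nilradical of the Lie algebra of $\mathcal B$. The conormal bundle of $X_u$ consists of the pairs $(F,\xi)$ such that $F\in X_u$, $\xi\in\mathfrak n$, and $\xi F_a\subset F_{a-1}$ for all $a$. Let $\Lambda_u$ be its closure.

The image of $\Lambda_u$ in $\mathfrak n$ is closed and depends only on $x=u^+$. We denote it by $\mathcal V_x$. By [19], it is the closure of the orbital variety indexed by the recording tableau of $x$, and its general element $\xi$ satisfies
$$\dim\ker\xi^a=\lambda(x)_1+\dots+\lambda(x)_a.$$
The conjectured description of the left order asserts that $y\le_Lx$ if and only if $\mathcal V_y\subset\mathcal V_x$.

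Consider the following elements of $S_{17}$:
$$\begin{aligned}
\mathbf x&=[4,3,2,9,8,7,13,12,11,14,1,16,6,15,5,17,10],\\
\mathbf x'&=[5,4,3,10,9,8,13,12,11,15,2,17,7,14,1,16,6],\\
\mathbf y&=[6,5,4,10,9,8,13,12,11,3,2,16,15,7,1,17,14].
\end{aligned}$$

**Theorem 2.2.1.** We have $\mathbf y\le_L\mathbf x'$, but $\mathcal V_{\mathbf y}\not\subset\mathcal V_{\mathbf x'}$.

### 2.3 Projective functors

Let $\theta_x$ be the indecomposable projective endofunctor of the principal block $\mathcal O_0$ that sends the dominant Verma module to the projective cover of $L_x$ [2]. The conjecture of [13] asserts that $\theta_xL_y$ is always zero or indecomposable.

**Theorem 2.3.1.** The $\mathfrak{sl}_{17}$-module $\theta_{\mathbf x^{-1}}L_{\mathbf y}$ is a direct sum of two nonzero modules. As $N$ varies, the number of indecomposable summands of $\theta_xL_y$ is unbounded.

## 3. Reduction to raising operators

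The aim of §3 is to replace the action of the whole Hecke algebra by that of raising monomials of one fixed weight.

### 3.1 Lattice words

**Lemma 3.1.1.** Let $d$ be a partition. Every homomorphism $\varphi:K_c\to K_d$ can be written over $\mathbb Q(v)$ as $\varphi'+\varphi''$, where

(a) $\varphi'$ is a linear combination of raising monomials, and

(b) the image of $\varphi''$ lies in the span of those $C'_z$ for which $\lambda(z)$ strictly dominates $d$.

*Proof.* By Theorem 1.2.4 and the triangular decomposition, $\varphi$ is a linear combination of composites
$$K_c\longrightarrow K_\nu\longrightarrow K_d,$$
where the first map is a raising monomial and the second is a lowering monomial. Here $\nu\trianglerighteq d$. The terms with $\nu=d$ make up $\varphi'$.

If $\nu\ne d$, then by Lemma 1.2.2 every basis element $C'_z$ of $K_\nu$ has $\lambda(z)$ strictly dominating $d$. The lowering monomial preserves this property, by Theorem 1.1.1(ii) and the remark following Theorem 1.2.4. $\square$

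**Proposition 3.1.2.** Let $u$ and $t$ be words of the same length, with $t$ a lattice word. Then $t^+\le_Lu^+$ if and only if $[EI_u:I_t]\ne0$ for some raising monomial $E$.

*Proof.* Sufficiency follows from the remark after Theorem 1.2.4.

Conversely, let $c$ and $d$ be the contents of $u$ and $t$. Suppose that $C'_{t^+}$ occurs in $hC'_{u^+}$, where $h$ is a product of elements $C'_s$. Since $C'_{w_d}C'_{t^+}$ is a nonzero multiple of $C'_{t^+}$, positivity shows that $C'_{t^+}$ also occurs in $C'_{w_d}hC'_{u^+}$.

Apply Lemma 3.1.1 to left multiplication by $C'_{w_d}h$. Since $\lambda(t^+)=d$, the element $C'_{t^+}$ does not occur in the image of $\varphi''$. It therefore occurs in $\varphi'(I_u)$, and hence in $EI_u$ for some raising monomial $E$. $\square$

### 3.2 Prefixes

Fix a word $\pi$ of length $m$, and put $r(a,j)=\#\{i\le j:\pi_i\le a\}$. In each partial flag variety, define
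$$\overline\Omega=\{F:\dim(F_a\cap G_j)\ge r(a,j)\text{ for all }a\text{ and all }j\le m\}.$$
This set is closed. Let $\Omega$ be its open subset on which all the inequalities are equalities.

The set $\Omega$ is a single orbit of the stabilizer of $G_1,\dots,G_m$. Passing to $V/G_m$ defines a smooth map $\operatorname{pr}$ from $\Omega$ to a partial flag variety of $V/G_m$, and $\operatorname{pr}^{-1}(X_u)=X_{\pi u}$.

We write $F\subset F'$ if $F_a\subset F'_a$ for all $a$. The following observation is immediate from the definitions.

$(*)$ If $F\in\overline\Omega$ and $F\subset F'$, then $F'\in\overline\Omega$. If in addition $F'\in\Omega$, then $F\in\Omega$ and $F_a\cap G_m=F'_a\cap G_m$ for all $a$.

**Lemma 3.2.1.** For all words $u,t$ and every raising monomial $E$, we have
$$[EI_{\pi u}:I_{\pi t}]=[EI_u:I_t].$$

*Proof.* The complex $I_{\pi u}$ is supported on $\overline\Omega$, and its restriction to $\Omega$ is a shift of $\operatorname{pr}^*I_u$. We claim that the analogous statement persists after applying a raising operator.

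The support remains in $\overline\Omega$, by $(*)$. Now fix $F'\in\Omega$. By $(*)$, the map $\operatorname{pr}$ identifies the flags $F\in\overline\Omega$ corresponding to $F'$ under the raising operator with the flags corresponding to $\operatorname{pr}(F')$. The inverse recovers $F_a$ as the preimage of $\operatorname{pr}(F)_a$ in $F'_a$. The claim follows by proper base change.

Thus $EI_{\pi u}$ restricts on $\Omega$ to a shift of $\operatorname{pr}^*EI_u$. The simple summands of $EI_{\pi u}$ that survive restriction are exactly those of the form $I_{\pi t}$. $\square$

If $t$ has length $n$, we can make $\pi t$ a lattice word by taking
$$\pi=1^{(k-1)n}\,2^{(k-2)n}\cdots(k-1)^n. \tag{1}$$
Combining Proposition 3.1.2 with Lemma 3.2.1 gives the following criterion.

**Theorem 3.2.2.** Let $u,t$ be words of the same length, and suppose that $\pi t$ is a lattice word. Then $(\pi t)^+\le_L(\pi u)^+$ if and only if $[EI_u:I_t]\ne0$ for some raising monomial $E$.

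*Proof of Theorem 2.1.3.* Let $s=s_a$. Take $u=x$, and obtain $t$ from $y$ by changing $a+1$ to $a$, so that $t^+=y$. The only raising monomial of the required weight is $E_a$, which acts on $I_u$ as left multiplication by $C'_s$. Apply Theorem 3.2.2 with the prefix (1). $\square$

## 4. Networks

We now construct pairs of words for which the criterion of Theorem 3.2.2 encodes a problem about graphs.

### 4.1 Definitions

**Definition 4.1.1.** A *network* has $2r$ *sites* $A_1,B_1,\dots,A_r,B_r$. Each site $S$ carries a vector space $V_S$, with
$$\dim V_{A_i}=2,\qquad \dim V_{B_i}=b_i+1\ge2.$$
The pair $\{A_i,B_i\}$ is the $i$-th *row*.

The sites are also partitioned into a totally ordered collection of *stars*. Each star has one *centre*, and its other sites are its *leaves*. We require the following conditions.

(N1) Each leaf has dimension 2 and lies in a later row than the centre of its star.

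(N2) The star containing $A_i$ strictly precedes the star containing $B_i$.

A *contact* is a pair $(S,T)$ consisting of the centre and a leaf of one star.

**Definition 4.1.2.** A *selection* is a set $\sigma$ containing exactly one site from each row. Let $\Gamma_\sigma$ be the commutative $\mathbb Q$-algebra with a generator $h_S$ for each site, and relations
$$h_S=0\quad(S\notin\sigma),\qquad h_S^{\dim V_S}=0\quad(S\in\sigma).$$
Let $\rho(\sigma)$ be the rank of multiplication by
$$\prod_{\text{contacts }(S,T)}(h_S+h_T)$$
on $\Gamma_\sigma$.

There is no cancellation in this product. Hence $\rho(\sigma)\ne0$ if and only if each contact can be assigned to one of its two ends so that only sites of $\sigma$ receive contacts, and each site $S$ receives at most $\dim V_S-1$ of them.

We use the alphabet $1,\dots,3r$. The $i$-th row is given the letters $a,a+1,a+2$, where $a=3i-2$. Let $c$ and $d$ be the contents whose restrictions to these three letters are
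$$c:\ (1,\,b_i+1,\,1),\qquad d:\ (b_i+2,\,1,\,0).$$

For a selection $\sigma$, let $E_\sigma$ be the product over the rows of the operators
$$E_{a+1}E_a^{(b_i+1)}\quad\text{if }A_i\in\sigma,\qquad E_a^{(b_i+1)}E_{a+1}\quad\text{if }B_i\in\sigma.$$
Operators belonging to different rows commute. Within a row, the Serre relations show that the two displayed monomials span their weight space. Therefore the $E_\sigma$ span all raising monomials that add $d-c$ to the content.

**Theorem 4.1.3.** Given a network, one can compute words $u$ and $t$ of contents $c$ and $d$, in time polynomial in $\sum_S\dim V_S$, such that
$$[E_\sigma I_u:I_t]=\rho(\sigma)\qquad\text{for every selection }\sigma.$$

The proof occupies §4.2 and §4.3.

### 4.2 A smooth chart

We use two total orders on the sites. The order $<_1$ is $A_1,B_1,A_2,B_2,\dots$. The order $<_0$ lists the stars in their given order; within each star it lists the centre first, and then the leaves in *decreasing* order for $<_1$. By (N1) and (N2), the two orders agree on each contact and on each row.

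Put $V=\bigoplus_SV_S$. Choose $G_\bullet$ to refine the flag obtained by adding the spaces $V_S$ in the order $<_0$. Let $P\supset\mathcal B$ be the stabilizer of that partial flag.

Put $R_i=V_{A_i}\oplus V_{B_i}$, and let $\Phi$ be the flag $R_1\subset R_1\oplus R_2\subset\cdots$. The group
$$U=1+\bigoplus_{i<j}\operatorname{Hom}(R_i,R_j)$$
acts freely on an open neighbourhood of $\Phi$, which is a single $U$-orbit.

Let $U'$ be the subgroup of $U$ formed from the blocks $\operatorname{Hom}(V_S,V_T)$ with $T<_0S$, and let $U''$ be the subgroup formed from the remaining blocks. Multiplication $U'\times U''\to U$ is an isomorphism of varieties, and $U'\subset\mathcal B$. Moreover,
$$\dim U'=\sum\dim V_S\cdot\dim V_T, \tag{2}$$
summed over the unordered pairs of sites on which the two orders disagree.

In each flag variety that we use, the *row flag* of $F$ is $F_3\subset F_6\subset\cdots$. The flags whose row flag lies in $U\Phi$ form an open set, which we call the *chart*. It is isomorphic to
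$$U'\times U''\times\prod_i\{\text{flags of the appropriate type in }R_i\}.$$
The locus where the first coordinate is $1$ is the *slice*. The intersection of any $\mathcal B$-stable set with the chart is the product of $U'$ with its intersection with the slice. The operators used in $E_\sigma$ do not change the row flag, and on the chart they affect only the flags in the $R_i$.

**Definition 4.2.1.** Let $Z$ be the variety of the following data:

- a hyperplane $H_S\subset V_S$ for each site $S$;
- a linear map $z_e:V_S/H_S\to H_T$ for each contact $e=(S,T)$.

It is a vector bundle over a product of projective spaces. We embed it as a closed subvariety of the slice in $\mathrm{Fl}_c$ by taking the element $1+\sum_ez_e$ of $U''$, together with the flags
$$H_{A_i}\subset V_{A_i}\oplus H_{B_i}\subset R_i.$$

**Lemma 4.2.2.** There is a word $u$, computable in polynomial time, such that $\overline{X_u}$ meets the slice in $Z$.

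*Proof.* Call the successive quotients of a flag its *pieces*. A *merge* forgets one member of a flag. A *split* chooses a new member of prescribed dimension between two consecutive members. A *swap* of adjacent pieces of dimensions $p,q$ is a merge followed by a split into pieces of dimensions $q,p$.

Start with the flag stabilized by $P$, and prescribe a sequence of such moves. The flags that can be reached form the image of a tower of Grassmannian bundles. This image is closed, irreducible and $\mathcal B$-stable, so it equals $\overline{X_u}$ for some $u$.

The word $u$ is computed one move at a time. A merge identifies two consecutive letters. A split divides a letter into two, giving the larger new letter to its earliest occurrences.

We prescribe the following moves.

1. Split each site $S$ into pieces of dimensions $\dim V_S-1$ and $1$.
2. In each star, take the leaves in the order $<_0$. Move the current leaf to the left, past the leaves already treated, until it is next to the centre. Then merge the last piece of the centre with the first piece of the leaf, and split the result into two pieces of dimension 1.
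3. Sort the sites into the order $<_1$ by exchanging adjacent sites that are out of order.
4. In each row, merge the two middle pieces.

An exchange of sites $S,T$ is carried out by four swaps, and contributes $\dim V_S\cdot\dim V_T$ to the dimension of the tower. Steps 2 and 3 exchange each pair on which $<_0$ and $<_1$ disagree exactly once, and they exchange no other pair. Each contact contributes 1. By (2), the tower has dimension $\dim U'+\dim Z$.

Next we show that every point of $Z$ can be reached. Choose complements to the $H_S$. At each stage, let $\Psi$ be the flag formed from the $H_S$ and their complements in the current order, and let $g$ be the product of the elements $1+z_e$ for the contacts treated so far. We claim that the flags $g\Psi$ follow the prescribed moves.

This is clear except at a contact $e=(S,T)$. There the members of $\Psi$ before the boundary between $S$ and $T$ lie in $\ker z_e$, and the members after it contain $\operatorname{im}z_e$. Thus $1+z_e$ changes only the member at the boundary, as required.

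No site is both a centre and a leaf, so the final value of $g$ is $1+\sum_ez_e$. Hence $Z\subset\overline{X_u}$. The intersection of $\overline{X_u}$ with the slice is irreducible of dimension at most $\dim Z$, and so equals $Z$. $\square$

In particular, $I_u$ is a shifted constant sheaf on the smooth variety $U'\times Z$ over the chart.

### 4.3 Computation of the multiplicities

A point of the slice in $\mathrm{Fl}_d$ consists of an element of $U''$ and hyperplanes $D_i\subset R_i$. Let
$$O=U'\times\{1\}\times\prod_i\{D_i:D_i\supset V_{A_i}\}.$$

This is a single $P$-orbit. Indeed, the Levi subgroup of $P$ is transitive on the choices of the $D_i$. The unipotent radical of $P$ is the product of $U'$ and a subgroup that fixes $\Phi$. That subgroup acts on $R_i$ through $1+\operatorname{Hom}(V_{B_i},V_{A_i})$, and so preserves every hyperplane containing $V_{A_i}$.

Let $X_t$ be the open $\mathcal B$-orbit in $O$. The word $t$ is obtained by listing the sites in the order $<_0$, writing $a\,a$ for $A_i$ and $(a+1)\,a^{b_i}$ for $B_i$, where $a=3i-2$.

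*Proof of Theorem 4.1.3.* Over the chart, $E_\sigma I_u$ is the direct image of a shifted constant sheaf on $U'\times Z_\sigma$. Here $Z_\sigma$ parametrizes a point of $Z$ together with hyperplanes $D_i\subset R_i$ satisfying
$$D_i=V_{A_i}\oplus H_{B_i}\quad\text{if }A_i\in\sigma,\qquad D_i\supset H_{A_i}\quad\text{if }B_i\in\sigma.$$
This follows directly from the order of the two raising operators in each row. The variety $Z_\sigma$ is smooth.

The preimage of $O$ is defined by the conditions that all $z_e$ vanish and that $D_i\supset V_{A_i}$ for all $i$. It is a fibre bundle over $O$ with fibre
$$Y=\prod_{A_i\in\sigma}\mathbb P^1\ \times\prod_{B_i\in\sigma}(\mathbb P^1\times\mathbb P^{b_i}).$$
In the first product, $H_{A_i}$ is free and $H_{B_i}$ is fixed. In the second, both are free.

Put $h_S=c_1(V_S/H_S)$ on $Y$. The normal bundle is a direct sum of line bundles of two kinds.

- A contact $(S,T)$ gives $\operatorname{Hom}(V_S/H_S,H_T)$. Its first Chern class is $-(h_S+h_T)$, since $\dim V_T=2$.
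- A row with $B_i\in\sigma$ gives $\operatorname{Hom}(V_{A_i}/H_{A_i},R_i/D_i)$. Its first Chern class on $Y$ is $-h_{A_i}$.

The Euler class is therefore
$$\pm\prod_{B_i\in\sigma}h_{A_i}\prod_{(S,T)}(h_S+h_T).$$
Multiplication by the first product identifies $\Gamma_\sigma$, as a module, with an ideal of $H^*(Y)$. So multiplication by the Euler class has rank $\rho(\sigma)$, and Lemma 1.3.1 completes the proof. $\square$

### 4.4 Vertex covers

*Proof of Theorem 2.1.1.* We reduce from the NP-complete problem of deciding whether a graph has a vertex cover with at most $\kappa$ vertices [4]. We may assume that $\kappa\ge1$ and that there are no isolated vertices. Order the vertices.

Form a network with the following rows, in this order:

- a row $0$, with $b_0=\kappa$;
- a row for each vertex $p$, with $b_p=\deg p$;
- a row for each edge $f$, with $b_f=1$.

The first star consists of $A_0$ alone. The second has centre $B_0$, and its leaves are the sites $A_p$. These are followed, in the order of the vertices, by one star with centre $B_p$ for each vertex $p$. For an edge $f=\{p,p'\}$ with $p<p'$, make $A_f$ a leaf of $B_p$ and make $B_f$ a leaf of $B_{p'}$. Conditions (N1) and (N2) hold.

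We claim that some selection has $\rho(\sigma)\ne0$ if and only if there is a vertex cover of size at most $\kappa$.

Suppose that $\rho(\sigma)\ne0$, and put $C=\{p:B_p\in\sigma\}$. For $p\in C$, the contact $(B_0,A_p)$ must be assigned to $B_0$. Hence $|C|\le\kappa$. For each edge $f$, one of $A_f,B_f$ is not selected. Its contact must be assigned to the centre of its star, so the corresponding end of $f$ lies in $C$. Thus $C$ is a vertex cover.

Conversely, let $C$ be a vertex cover with $|C|\le\kappa$. Select $B_0$. Select $B_p$ for $p\in C$, and $A_p$ for $p\notin C$. For each edge, choose an end in $C$ and select the leaf attached to the other end. Assign each contact to its leaf if that leaf is selected, and to its centre otherwise. Then $B_0$ receives $|C|$ contacts, and each selected $B_p$ receives at most $\deg p$. Hence $\rho(\sigma)\ne0$, which proves the claim.

Let $u,t$ be given by Theorem 4.1.3, and let $\pi$ be the prefix (1). The $E_\sigma$ span the relevant raising monomials. Theorem 3.2.2 therefore shows that
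$$(\pi t)^+\le_L(\pi u)^+$$
if and only if the graph has a vertex cover of size at most $\kappa$. Both permutations are computable in polynomial time. $\square$

## 5. Two counterexamples

### 5.1 A network with two rows

Take two rows, with $b_1=b_2=1$. The stars are $\{A_1,A_2\}$ and $\{B_1,B_2\}$, with centres in the first row. The product in Definition 4.1.2 is
$$(h_{A_1}+h_{A_2})(h_{B_1}+h_{B_2}).$$
Consequently
$$\rho(\{A_1,B_2\})=\rho(\{B_1,A_2\})=1,\qquad \rho(\{A_1,A_2\})=\rho(\{B_1,B_2\})=0. \tag{3}$$

The procedures of §4 give $u=41525263$ and $t=11442154$. We also use the words
$$w=41524152,\qquad t_0=11442255,\qquad \pi=111222333.$$
The word $\pi t$ is a lattice word, and
$$\mathbf x=(\pi u)^+,\qquad \mathbf x'=(\pi w)^+,\qquad \mathbf y=(\pi t)^+.$$
The permutations $w^+=62845173$ and $t_0^+=21654387$ give the Kashiwara–Saito singularity.

Let $Z'$ be the variety of points of $Z$ together with planes $Q_i$ such that
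$$H_{A_i}\subset Q_i\subset V_{A_i}\oplus H_{B_i}\qquad(i=1,2).$$
It is smooth of dimension 8. Let $f$ be the map from $Z'$ to the slice that forgets the $H_S$.

Over the chart, $E_2E_1E_5E_4I_u$ is the direct image of a shifted constant sheaf on $U'\times Z'$. The rule for merges and splits shows that $f(Z')$ is the intersection of $\overline{X_w}$ with the slice. The point where all $z_e=0$ and $Q_i=V_{A_i}$ is the intersection of $X_{t_0}$ with the slice.

**Lemma 5.1.1.** We have $[E_1E_4I_w:I_t]=1$.

*Proof.* The two contacts and the two rows form a cycle of length 4 on the sites. At a given point, call a contact $e$ *active* if $z_e\ne0$, and call row $i$ *active* if $Q_i\ne V_{A_i}$. An active edge determines the lines $H_S$ at both its ends.

Fix a set of $j$ active edges, and suppose that they miss $q$ sites. The corresponding locus in $f(Z')$ has dimension $j+4-q$, and its fibres are $(\mathbb P^1)^q$. If $0<j<4$, then $q\le3-j$, so
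$$(j+4-q)+2q<8.$$
For $j=4$ the fibre is a point, and for $j=0$ it is $(\mathbb P^1)^4$.

Thus $f$ is semismall, and only these last two loci are relevant. Their fibres are irreducible, so the decomposition theorem gives
$$E_2E_1E_5E_4I_u\cong I_w\oplus I_{t_0}\qquad\text{over the chart}.$$

Now apply $E_1E_4$. The Serre relation
$$E_aE_{a+1}E_a=E_a^{(2)}E_{a+1}+E_{a+1}E_a^{(2)}$$
turns the left side into $\sum_\sigma E_\sigma I_u$. By (3), this contains $I_t$ twice.

Over the chart, $E_1E_4I_{t_0}$ is the shifted constant sheaf on $O$, so it contains $I_t$ once. The other copy lies in $E_1E_4I_w$. $\square$

### 5.2 Orbital varieties

*Proof of Theorem 2.2.1.* Lemma 5.1.1 and Theorem 3.2.2 give $\mathbf y\le_L\mathbf x'$. Suppose, for a contradiction, that $\mathcal V_{\mathbf y}\subset\mathcal V_{\mathbf x'}$.

We first remove the prefix. Take a general point $(F',\xi)$ of the conormal bundle of $X_{\pi t}$. Since $\pi t$ is a lattice word, comparison of dimensions gives $F'_a=\ker\xi^a$ for all $a$. By assumption there is a flag $F$ with $(F,\xi)\in\Lambda_{\pi w}$. Then $F_a\subset\ker\xi^a$, so $F\subset F'$. By $(*)$, both flags lie in $\Omega$.

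Passing to $V/G_9$ maps the conormal bundle of $X_{\pi w}$ to that of $X_w$. It maps the conormal bundle of $X_{\pi t}$ *onto* that of $X_t$: choose a complement to $G_9$ compatible with both $F'$ and $G_\bullet$, and extend an endomorphism of the quotient by zero.

We have therefore obtained a general conormal pair $(F',\xi)$ for $X_t$, and a flag $F\subset F'$ with
$$(F,\xi)\in\Lambda_w. \tag{4}$$
We may assume that $F'$ lies in the slice. It is given by hyperplanes $D_i=V_{A_i}\oplus M_i$, where $M_i$ is a line in $V_{B_i}$. The flag $F$ has the same row flag as $F'$, and is given by planes $Q_i\subset D_i$.

The conormal space at $F'$ consists of the endomorphisms with arbitrary blocks
$$\eta_A:V_{A_2}\to V_{A_1},\qquad \eta_B:V_{B_2}\to V_{B_1},\qquad \zeta_i:V_{B_i}/M_i\to V_{A_i},$$
together with an arbitrary block $V_{B_2}\to V_{A_1}$. Since $\xi$ is general, $\eta_A$ and $\eta_B$ are invertible, each $J_i=\operatorname{im}\zeta_i$ is a line, and
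$$\eta_A(J_2)\ne J_1,\qquad \eta_B(M_2)\ne M_1. \tag{5}$$
Compatibility of $\xi$ with $F$ gives $J_i\subset Q_i$.

We may ignore the factor $U'$. By (4) and the properness of $f$, there are points $p_n\to p$ in $Z'$, with $f(p)=F$, and covectors $\xi_n\to\xi$, such that all four edges are active at $p_n$ and $\xi_n$ annihilates the image of $df_{p_n}$. Thus $\xi$ annihilates the image of $df_p$.

Let $(H_S)$ be the lines belonging to $p$. Varying the maps $z_e$, and using the trace pairing, gives
$$\eta_A(H_{A_2})=H_{A_1},\qquad \eta_B(H_{B_2})=H_{B_1}. \tag{6}$$
We also have, for each $i$,
$$H_{A_i}=J_i\quad\text{or}\quad H_{B_i}=M_i. \tag{7}$$
Indeed, if $Q_i=V_{A_i}$, then varying $Q_i$ gives $\zeta_i(H_{B_i})\subset H_{A_i}$, which is (7). If $Q_i\ne V_{A_i}$, then both alternatives hold, because
$$H_{A_i}=Q_i\cap V_{A_i}=J_i,\qquad V_{A_i}\oplus H_{B_i}=Q_i+V_{A_i}=D_i.$$

By (5) and (6), the first alternative of (7) holds for at most one value of $i$, and so does the second. Hence exactly one alternative holds in each row, and $Q_i=V_{A_i}$ for both rows.

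It also follows that the four bilinear equations (6) and (7) have independent differentials at $(H_S)$. Locally they identify $H_{A_1}$ with $H_{A_2}$, identify $H_{B_1}$ with $H_{B_2}$, and fix one line in each of these pairs.

Near $p$, write each $Q_i$ as the graph of a map $V_{A_i}/H_{A_i}\to H_{B_i}$. Then $Z'$ is locally a vector bundle over $(\mathbb P^1)^4$, with fibre coordinates $\tau_1,\dots,\tau_4$, and $f$ is linear on its fibres. Regard $\xi_n$ as a linear function in these coordinates on the slice. Its pullback to $Z'$ has the form
$$\sum_{e=1}^4\tau_e\,s_{e,n}(H),$$
where the functions $s_{e,n}$ converge to the four bilinear equations above.

The differential of this function vanishes at $p_n$, so $\sum_e\tau_e\,ds_{e,n}=0$ there. For large $n$ the four differentials are independent, and hence all $\tau_e$ vanish at $p_n$. This contradicts the fact that all four edges are active at $p_n$. $\square$

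### 5.3 Projective functors

**Proposition 5.3.1.** Suppose that a network has $\rho(\sigma)\le1$ for every selection. Let $u,t$ be its words, and let $\pi t$ be a lattice word. Put $x=(\pi u)^+$ and $y=(\pi t)^+$. Then $\theta_{x^{-1}}L_y$ is a direct sum of nonzero modules indexed by the selections with $\rho(\sigma)=1$.

*Proof.* In this proof, $c$ and $d$ denote the contents of $\pi u$ and $\pi t$.

In the correspondence defining $E_\sigma:K_c\to K_d$, the intermediate flags are determined by the first flag $F$ and the last flag $F'$. The pairs that occur satisfy $F\subset F'$ and have the same row flag. In addition they satisfy $F'_a\subset F_{a+1}$ whenever $A_i\in\sigma$, where $a=3i-2$.

These conditions define a tower of Grassmannian bundles, and different selections give different subvarieties. By Theorem 1.2.4, we therefore have $E_\sigma=\varphi_{z_\sigma}$ for distinct longest double coset representatives $z_\sigma$.

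Suppose that $z$ is longest in $W_dzW_c$ and that $\lambda(z)=d$. Apply Lemma 3.1.1 to $\varphi_z$ and evaluate at $C'_{w_c}$. Comparing coefficients of $C'_z$ shows that
$$z=z_\sigma\quad\text{for some selection }\sigma. \tag{8}$$

We use the following standard facts about projective functors [2, 14].

- They have projective functors as left and right adjoints, and they commute with duality.
- The multiplicity $[\theta_{x^{-1}}L_y:L_z]$ is the coefficient of $C'_y$ in $C'_zC'_x$, evaluated at $v=1$.
- Let $T$ be translation to an integral block with stabilizer $W_c$, and let $T^*$ be its adjoint. Then $T^*$ is faithful, and $TT^*$ is a sum of $|W_c|$ copies of the identity.
- The simple modules of that block are the $TL_z$ with $z$ longest in $zW_c$, and $T$ kills the other $L_z$.

Since $x^{-1}$ is longest in $x^{-1}W_c$, the classification of projective functors gives $\theta_{x^{-1}}\cong T^*\psi$ for some projective functor $\psi$. Put $M=\psi L_y$. This module is self-dual.

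At $v=1$ we have $C'_{z_\sigma}C'_x=|W_c|\,\varphi_{z_\sigma}(C'_x)$. The facts above, with Lemma 3.2.1 and Theorem 4.1.3, give
$$[M:TL_{z_\sigma}]=[E_\sigma I_{\pi u}:I_{\pi t}]=\rho(\sigma). \tag{9}$$

Now let $TL_z$ be a simple quotient of $M$. Then $L_z$ is a composition factor of $\theta_{x^{-1}}L_y$, so $y\le_Rz$. By adjunction, $L_y$ is a composition factor of the image of $L_z$ under a projective functor, so $z\le_Ry$.

By Theorem 1.1.1, the element $z$ has the same left descent set as $y$, and $\lambda(z)=\lambda(y)=d$. Thus (8) applies. By (9), every simple quotient of $M$ occurs exactly once as a composition factor.

By self-duality, such a quotient $L$ is also a submodule. The composite $L\to M\to L$ is nonzero, since otherwise $L$ would occur twice. Hence $L$ is a direct summand. Its complement is self-dual and has the same multiplicity property, so induction shows that $M$ is semisimple.

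It follows from (8) and (9) that
$$M\cong\bigoplus_{\rho(\sigma)=1}TL_{z_\sigma}.$$
Applying the faithful functor $T^*$ completes the proof. $\square$

*Proof of Theorem 2.3.1.* The first assertion follows from (3) and Proposition 5.3.1. For the second, take a disjoint union of $j$ copies of the network in §5.1. The ranks $\rho$ multiply over the copies, so all of them are at most 1, and exactly $2^j$ of them equal 1. Apply Proposition 5.3.1 with the prefix (1). $\square$

### 5.4 Concluding remarks

We do not know whether the relation $y\le_Lx$ belongs to NP. Theorem 2.1.3 shows that, if it does, then every arrow of the Kazhdan–Lusztig graph of $S_n$ has a certificate checkable in polynomial time.

The tableaux in the proof of Theorem 2.1.1 have an unbounded number of columns. For two columns, which is the fully commutative case, Temperley–Lieb diagrams decide the order in polynomial time. Our methods leave open whether the problem is already NP-hard for some fixed number of columns. We also do not claim that 17 is the least degree in which either conjecture fails.
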